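\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,textwidth=150mm,textheight=230mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\mathbb E}
\newcommand{\tp}{\widehat\otimes_{\pi}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bb}{\mathbf b}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\allowdisplaybreaks[2]
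\title[Tensor products and reflexive spaces of operators]
{Tensor Products and a Reflexive Space of Operators That Are Not All Compact}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B28; Secondary 46B10, 46B20, 47L05}
\keywords{Reflexivity, compact operator, projective tensor product,
approximation property, uniform convexity, inductive construction}
\begin{document}
\begin{abstract}
We construct a separable uniformly convex Banach space $X$ such that
$\cL(X,X^*)$ is reflexive and yet contains a noncompact operator. Thus the
approximation property cannot be removed from the reflexivity criterion of
Ruckle and Holub, which answers a question going back to 1973. The compact
operators form a hyperplane of $\cL(X,X^*)$, namely the annihilator of a single
element of the projective tensor square of $X$. The modulus of convexity of $X$
can have any prescribed power type $q>2$. We also show that a reflexive space
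of operators can contain an operator which does not attain its norm.
\end{abstract}
\maketitle

\section{Introduction}
We work with real Banach spaces. The bounded and the compact operators from
$E$ to $F$ form the spaces $\cL(E,F)$ and $\cK(E,F)$. For nonzero $E$ and $F$
the space $\cL(E,F)$ contains copies of $E^*$ and $F$, so it can be reflexive
only if $E$ and $F$ are. The classical criterion is due to Holub \cite{Holub}.

\begin{theorem}\label{thm:holub}
Let $E$ and $F$ be reflexive, and let one of them have the approximation
property. Then the following conditions are equivalent.
\begin{enumerate}
\item $\cL(E,F)$ is reflexive.
\item $\cL(E,F)=\cK(E,F)$.
\item Every operator from $E$ to $F$ attains its norm.
\end{enumerate}
\end{theorem}

Ruckle \cite{Ruckle} had proved the equivalence of (1) and (2) when both
spaces have the approximation property. The implication from (2) to (1) needs
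no such hypothesis; see \cite{Kalton} or \cite[Theorem~4.19]{Ryan}. Holub
suggested that the hypothesis might be dropped altogether. It has since been
weakened to the compact approximation property \cite{GS,Mujica}, and Dantas,
Jung and Mart\'inez-Cervantes proved a version under an approximation
condition on the pair $(E,F)$ \cite{DJM}. To our knowledge it has remained open
whether (1) implies (2) in general; for the criterion as it stands in recent
work, see \cite{AMRR}. We show that (1) implies neither (2) nor (3).

Two further results are close to ours. Argyros and Haydon \cite{AH}
constructed a space $E$ for which $\cK(E,E)$ is a hyperplane of $\cL(E,E)$, but
that space is not reflexive. We know of no earlier pair of reflexive spaces
for which $\cK(E,F)$ is a proper complemented subspace of $\cL(E,F)$. Rueda
Zoca \cite{RZ} proved that the projective tensor product of two
infinite-dimensional superreflexive spaces is never superreflexive. So,
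although our space is uniformly convex, the reflexivity of its operator space
cannot be improved to superreflexivity.

The construction bears some resemblance to Hamad's counterexamples to the
stability of the Daugavet property under tensor products \cite{Hamad}. There a
space is grown in countably many steps. Each step makes a prescribed vector
almost an average of new unit vectors, and an estimate independent of the
number of steps shows that the trace on a Euclidean plane keeps control of the
tensor square. Each of our steps makes large
multiples of prescribed tensors into averages of products of new vectors, while
one bilinear form, induced by the determinant on the plane, stays bounded
throughout. The steps themselves differ from those of \cite{Hamad} and use
several known ideas. The coding in Section~5 is that of Maurey and
Rosenthal \cite{MR}; see also \cite{GM}. The convergent sequence of normalized
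traces in Section~8 follows Enflo and Davie \cite{Enflo,Davie}. The set system
in Section~2 is the polynomial design of Nisan and Wigderson \cite{NW}. The
norm in Section~6 is a real interpolation norm, and its uniform convexity is
proved along the lines of Beauzamy \cite{Beauzamy}.

We identify $\cL(X,X^*)$ with the space of bounded bilinear forms on
$X\times X$, and hence with the dual of the projective tensor product
$X\tp X$; see \cite{Ryan}. A form is called compact if its operator is compact.
For reflexive $X$, a form $B$ is compact if and only if $B(x_t,y_t)\to0$ for all
weakly null sequences $(x_t)$ and $(y_t)$. The symbol $\av$ denotes the average
over independent signs $\sigma_t=\pm1$. We often use the identity
\begin{equation}\label{eq:signs}
 \av\Bigl[\Bigl(\sum_t\sigma_tx_t\Bigr)\otimes
          \Bigl(\sum_t\sigma_ty_t\Bigr)\Bigr]=\sum_t x_t\otimes y_t .
\end{equation}

Let $H$ be the Euclidean plane, let $\cH=\ell_2(\N;H)$ with norm
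$\norm\cdot_2$, and let $c_{00}$ be the subspace of finitely supported
sequences. The two standard basis vectors of the $n$th copy of $H$ are $e_n$
and $f_n$. For $x,y\in\cH$ and a bounded set $D\subset\cH$ put
\[
 \beta(x,y)=\sum_n\det\bigl(x(n),y(n)\bigr),\qquad
 [x,y]=\sum_n\norm{x(n)}\,\norm{y(n)},\qquad
 [x,D]=\sup_{y\in D}[x,y].
\]
Then $\beta(x,x)=0$, $\beta(e_n,f_n)=1$ and
$|\beta(x,y)|\le[x,y]\le\norm x_2\norm y_2$. Moreover, $[\,\cdot\,,D]$ is a
continuous seminorm on $\cH$.

\begin{theorem}\label{thm:main}
For every $q>2$ there are a separable Banach space $X$, with modulus of
convexity of power type $q$, and a noncompact operator $T\colon X\to X^*$ such
that
\[
 X\tp X\qquad\text{and}\qquad\cL(X,X^*)
\]
are reflexive. More precisely, there is $\tau\in X\tp X$ with
$\langle T,\tau\rangle=1$ whose annihilator is $\cK(X,X^*)$. In particular,
\[
 \cL(X,X^*)=\R T\oplus\cK(X,X^*).
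\]
\end{theorem}

The space $X$ is a completion of $c_{00}$, and $T$ is the operator of $\beta$.
Section~2 introduces finite sets which link one normalized trace to the next.
Sections~3 and~4 construct an increasing sequence of subsets of $c_{00}$ and
estimate sums of disjoint vectors in them. Section~5 uses these subsets to add
the special vectors, and Section~6 defines $X$. In Section~7 we determine the
bilinear forms on $X$ up to compact ones. The proof of Theorem~\ref{thm:main}
is completed in Section~8. Section~9 treats norm attainment and polynomials.

\section{A finite-dimensional step}

Fix $q>2$. Choose $0<\delta<1/16$ so small that the numbers
\[
 \theta=1-8\delta,\qquad p=2/\theta^2
\]
satisfy $p/\theta\le q$. Put $N_j=2^{(j+3)!}$ for $j\ge0$. Then
\begin{equation}\label{eq:scales}
 N_j=N_{j-1}^{\,j+3}\ge N_{j-1}^4\quad(j\ge1),\qquad
 \sum_{j\ge1}N_j^{-1/8}\le1 .
\end{equation}

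By a \emph{generating set} we mean a nonempty set $G\subset c_{00}$ which is
weakly compact in $\cH$, together with a number $h_G\ge1$ such that
$\norm x_2\le h_G$ on $G$. For two generating sets let
\[
 \kappa(G,G')=\sup_{x\in G,\ y\in G'}|\beta(x,y)|,\qquad
 \gamma(G,G')=\kappa(G,G')^{4\delta}(h_Gh_{G'})^{1-4\delta}.
\]
We shall construct a countable family of generating sets over which $\gamma$ is
summable. Its finite members are defined in this section.

For $n\ge1$ put $M_n=N_{2n}$ and $d_n=2(2n+4)(2n+5)-1$, so that
$M_{n+1}^2=M_n^{d_n+1}$. Split $\N$ into consecutive intervals $I_1,I_2,\ldots$
with $|I_n|=M_n^2$.

\begin{lemma}\label{lem:design}
There are a partition $\mathcal E_n$ of $I_{n+1}$ into sets of cardinality
$M_n$ and a map $\varphi=\varphi_n\colon I_{n+1}\to I_n$ such that
\begin{enumerate}
\item $\varphi$ is injective on each $E\in\mathcal E_n$;
\item $|\varphi(E)\cap\varphi(E')|\le d_n$ for distinct $E,E'\in\mathcal E_n$;
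\item all fibres of $\varphi$ have the same cardinality, which is at least
$M_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $M_n$ is a power of two, there is a field $\mathbb F$ with $M_n$ elements.
Identify $I_n$ with $\mathbb F^2$. Identify $I_{n+1}$ with the set of pairs
$(P,s)$, where $P$ is a polynomial over $\mathbb F$ of degree less than $d_n$
and $s\in\mathbb F$. Let the members of $\mathcal E_n$ be the sets
$\{P\}\times\mathbb F$, and put $\varphi(P,s)=(s,P(s))$. Two distinct
polynomials agree at fewer than $d_n$ points, and every fibre has
$M_n^{d_n-1}$ elements.
\end{proof}

Let $\Lambda_n$ be the finite set of all vectors
\begin{equation}\label{eq:links}
 M_n^{\delta-1/2}\sum_{i\in E}\sigma_i(e_{\varphi(i)}+e_i),\qquad
 M_n^{\delta-1/2}\sum_{i\in E}\sigma_i(f_{\varphi(i)}-f_i),
\end{equation}
where $E\in\mathcal E_n$ and $\sigma_i=\pm1$. It is a generating set with
$h_{\Lambda_n}=2M_n^\delta$.

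\begin{lemma}\label{lem:links}
If $G$ is a generating set and $\kappa(\Lambda_n,G)\le AM_n^{\delta-1/2}$ with
$A\ge1$, then
\begin{equation}\label{eq:linkgamma}
 \gamma(\Lambda_n,G)\le2Ah_GM_n^{-\delta}.
\end{equation}
Moreover, $\sum_{n,n'}\gamma(\Lambda_n,\Lambda_{n'})<\infty$.
\end{lemma}

\begin{proof}
The first assertion follows from
$4\delta(\delta-\frac12)+\delta(1-4\delta)=-\delta$.

Two vectors in \eqref{eq:links} with the same $E$ have $\beta$-pairing zero.
Indeed, terms with different $i$ have disjoint supports, $\beta$ is
alternating, and $\beta(e_{\varphi(i)}+e_i,f_{\varphi(i)}-f_i)=0$. Two vectors
with different $E$ have at most $d_n$ points of support in common. Hence
\[
 \kappa(\Lambda_n,\Lambda_n)\le d_nM_n^{2\delta-1},\qquad
 \gamma(\Lambda_n,\Lambda_n)\le4d_nM_n^{-2\delta}.
\]
A vector of $\Lambda_{n-1}$ has $M_{n-1}$ nonzero coordinates in $I_n$, each of
norm at most one. So \eqref{eq:linkgamma} applies with $A=M_{n-1}$ and gives
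$\gamma(\Lambda_n,\Lambda_{n-1})\le4M_{n-1}^2M_n^{-\delta}$. Both bounds are
summable in $n$ by \eqref{eq:scales}. If $|n-n'|\ge2$, the supports are disjoint
and $\gamma(\Lambda_n,\Lambda_{n'})=0$.
\end{proof}

\section{The inductive construction}

Put $\rho_0=1$. For $\ell\ge1$ choose successively an integer $L_\ell\ge2$ with
\begin{equation}\label{eq:L}
 2\rho_{\ell-1}^2L_\ell^{-2\delta}\le2^{-\ell},
\end{equation}
and put $\rho_\ell=L_\ell\rho_{\ell-1}$. Choose pairwise disjoint infinite sets
$J_1,J_2,\ldots$ of odd positive integers such that
\begin{equation}\label{eq:J}
 \rho_\ell^3N_j^{-\delta}\le2^{-\ell}\qquad(j\in J_\ell).
\end{equation}

Let $D_0$ consist of the vectors of norm at most one in $\cH$ whose support has
at most one point. Suppose that $D_{\ell-1}$ has been defined. For
$j\in J_\ell$ let $A_\ell^j$ be the set of all vectors
\begin{equation}\label{eq:A}
\begin{gathered}
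 z=N_j^{-1/2}(z_1+\dots+z_{N_j}),\qquad z_1,\ldots,z_{N_j}\in D_{\ell-1},\\
 \text{such that}\qquad\norm z_2\le\rho_{\ell-1}
 \qquad\text{and}\qquad[z,D_{\ell-1}]\le N_j^{-1/4}.
\end{gathered}
\end{equation}
Put $A_\ell=\bigcup_{j\in J_\ell}A_\ell^j$, and let $D_\ell$ be the set of all
sums of $L_\ell$ elements of $D_{\ell-1}\cup A_\ell$.

We call a set $D$ \emph{solid} if $y\in D$ whenever $x\in D$ and
$\norm{y(n)}\le\norm{x(n)}$ for all $n$.

\begin{lemma}\label{lem:D}
The sets $D_\ell$ and $A_\ell^j$ are solid subsets of $c_{00}$, and they are
weakly compact in $\cH$. One has $\norm x_2\le\rho_\ell$ on $D_\ell$, and
\[
 D_{\ell-1}\subset D_{\ell-1}+D_{\ell-1}\subset D_\ell .
\]
Consequently every finite subset of $c_{00}$, and every set $D_m+CD_0$ with
$C>0$, is contained in some $D_\ell$.
\end{lemma}

\begin{proof}
A sum of solid sets is solid. Indeed, if
$\norm{y(n)}\le\sum_k\norm{a_k(n)}$, then $y=\sum_ky_k$, where
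$y_k(n)=y(n)\norm{a_k(n)}/\sum_i\norm{a_i(n)}$ (and $0/0=0$), and
$\norm{y_k(n)}\le\norm{a_k(n)}$. Solidity, the norm bound and the inclusions
now follow by induction, and the last assertion follows from these.

The set $D_0$ is weakly compact. Suppose that $D_{\ell-1}$ is weakly compact.
Then so is $A_\ell^j$, because the two inequalities in \eqref{eq:A} define
closed convex sets. For $z\in A_\ell^j$ we have
$\sup_n\norm{z(n)}=[z,D_0]\le N_j^{-1/4}$. Hence a sequence in $A_\ell$ either
has a subsequence in a single $A_\ell^j$ or converges weakly to
$0\in A_\ell$. Thus $A_\ell$ is weakly compact, and so is $D_\ell$.
\end{proof}

By solidity, the summands in the definitions of $A_\ell^j$ and $D_\ell$ can
always be restricted to the support of their sum.

Vectors at different scales are almost orthogonal. If $i<j$ belong to $J_\ell$,
$z\in A_\ell^i$ and $z'\in A_\ell^j$, then \eqref{eq:A} and \eqref{eq:scales}
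give
\begin{equation}\label{eq:orth}
 [z,z']\le N_i^{1/2}[z',D_{\ell-1}]\le N_i^{1/2}N_j^{-1/4}\le N_j^{-1/8}.
\end{equation}

\section{An estimate for disjoint sequences}

We now show that sums of disjoint vectors are small against $D_\ell$ at every
scale which was not used to build $D_\ell$.

\begin{lemma}\label{lem:step}
Let $\ell,j\ge1$ with $j\notin J_\ell$, and let $s$ be a sum of at most $N_j$
elements of $D_{\ell-1}$. Then
\begin{equation}\label{eq:step}
 [s,D_\ell]\le L_\ell N_{j-1}\max\{1,[s,D_{\ell-1}]\}.
\end{equation}
In particular, if $s$ is a sum of at most $M_n$ disjointly supported elements
of $D_0$, then
\begin{equation}\label{eq:unit}
 [s,D_\ell]\le\rho_\ell N_{2n-1}^{\,\ell}\qquad(\ell\ge0).
\end{equation}
\end{lemma}

\begin{proof}
We have $[s,D_\ell]\le L_\ell\max\{[s,D_{\ell-1}],[s,A_\ell]\}$. Let
$z\in A_\ell^i$, so that $i\ne j$. If $i<j$, then
$[s,z]\le N_i^{1/2}[s,D_{\ell-1}]\le N_{j-1}[s,D_{\ell-1}]$. If $i>j$, then
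$[s,z]\le N_j[z,D_{\ell-1}]\le N_jN_i^{-1/4}\le1$. This proves
\eqref{eq:step}.

In the second assertion $[s,D_0]\le1$, and $j=2n$ belongs to none of the sets
$J_\ell$. So \eqref{eq:unit} follows by induction on $\ell$.
\end{proof}

\begin{proposition}\label{prop:thin}
Let $\ell\ge0$, and let $(x_t)$ be a disjointly supported sequence in $D_\ell$.
There are an infinite set $M\subset\N$ and a constant $C\ge1$ such that
\[
 \Bigl[\,\sum_{t\in F}x_t,\,D_\ell\Bigr]\le CN_{j-1}^{\,\ell}
\]
whenever $j\ge1$, $j\notin J_1\cup\dots\cup J_\ell$, $F\subset M$ and
$|F|\le N_j$.
\end{proposition}

\begin{proof}
We use induction on $\ell$. For $\ell=0$ take $M=\N$ and $C=1$. Let $\ell\ge1$.
The sequence $(x_t)$ is a sum of $L_\ell$ disjointly supported sequences in
$D_{\ell-1}\cup A_\ell$. We may treat these one after another, shrinking $M$
each time, and then add the estimates. After passing to a subsequence, there
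are three cases.

First, suppose that all $x_t$ lie in $D_{\ell-1}$. The assertion follows from
the induction hypothesis and \eqref{eq:step}.

Second, suppose that all $x_t$ lie in the same set $A_\ell^i$. Then $(x_t)$ is a
sum of $N_i$ disjointly supported sequences in $D_{\ell-1}$, and the first case
applies to each of them.

Third, suppose that $x_t\in A_\ell^{i_t}$ with $i_1<i_2<\cdots$. For
$y\in D_{\ell-1}$ we have $\sum_t[x_t,y]\le\sum_tN_{i_t}^{-1/4}\le1$. For
$y\in A_\ell^i$, at most one $t$ has $i_t=i$, so \eqref{eq:orth} gives
\[
 \sum_t[x_t,y]\le\rho_{\ell-1}^2+\sum_tN_{i_t}^{-1/8}\le\rho_{\ell-1}^2+1 .
\]
Thus $[\sum_{t\in F}x_t,D_\ell]\le L_\ell(\rho_{\ell-1}^2+1)$ for every finite
set $F$.
\end{proof}

\section{The special vectors}

For $\ell\ge0$ put
\[
 c_{\ell,n}=4\rho_\ell^2N_{2n-1}^{\,\ell}M_n^{-\delta}.
\]
Since $N_{2n-1}=M_n^{1/(2n+3)}$, the series $\sum_nc_{\ell,n}$ converges for
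each $\ell$. For $\ell\ge1$ choose $n_\ell$ with
$\sum_{n\ge n_\ell}c_{\ell,n}\le2^{-\ell}$.

A vector of $c_{00}$ is \emph{rational} if its coordinates lie in
$\mathbb Q^2$. A finite or infinite family of pairs $(x_t,y_t)$ is a
\emph{disjoint family in} $D_m$ if all $x_t$ and $y_t$ are rational vectors of
$D_m$ and the sets $\supp x_t\cup\supp y_t$ are pairwise disjoint.

Fix $\ell\ge1$. A \emph{block of type} $j\in J_\ell$ is a disjoint family
$\bb=((x_t,y_t))_{t\le N_j}$ in $D_{\ell-1}$, supported in
$\bigcup_{n>n_\ell}I_n$, such that
\[
 \beta(x_t,y_t)=0\quad(t\le N_j),\qquad
 N_j^{-1/2}\sum_tx_t\in A_\ell^j,\qquad
 N_j^{-1/2}\sum_ty_t\in A_\ell^j .
\]
Let $V(\bb)$ consist of the vectors $N_j^{-1/2}\sum_t\sigma_tx_t$ and
$N_j^{-1/2}\sum_t\sigma_ty_t$, for all choices of signs. By solidity,
$V(\bb)\subset A_\ell^j$. Since the family is disjoint and $\beta$ is
alternating,
\begin{equation}\label{eq:isotropic}
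 \beta(v,v')=0\qquad(v,v'\in V(\bb)).
\end{equation}

There are only countably many finite sequences $\mathbf s$ of blocks, the empty
sequence included. Assign to them pairwise disjoint infinite sets
$J_\ell(\mathbf s)\subset J_\ell$. A sequence $(\bb_1,\ldots,\bb_{L_\ell})$ of
blocks with pairwise disjoint supports is \emph{special} if, for every $k$, the
type of $\bb_k$ belongs to $J_\ell(\bb_1,\ldots,\bb_{k-1})$.

Let $G_\ell$ be the weak closure in $\cH$ of the set consisting of $0$ and all
vectors
\begin{equation}\label{eq:special}
 L_\ell^{\delta-1/2}(v_1+\dots+v_{L_\ell}),\qquad v_k\in V(\bb_k),
\end{equation}
where $(\bb_1,\ldots,\bb_{L_\ell})$ is special. By Lemma~\ref{lem:D},
$G_\ell\subset D_\ell\subset c_{00}$. The $v_k$ have disjoint supports, so
$G_\ell$ is a generating set with
\[
 h_{G_\ell}=L_\ell^\delta\rho_{\ell-1}\le\rho_\ell .
\]
Finally, put $G_0=D_0$ and $h_{G_0}=1$. Let $\cG$ be the family of all sets
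$G_\ell$, $\ell\ge0$, and $\Lambda_n$, $n\ge1$. Every member of $\cG$ is
contained in some $D_m$.

\begin{proposition}\label{prop:summable}
One has $\sum_{G,G'\in\cG}\gamma(G,G')<\infty$.
\end{proposition}

\begin{proof}
The form $\beta$ is separately weakly continuous on $\cH$. To estimate $\kappa$
it therefore suffices to consider the vectors \eqref{eq:special}. Fix
$\ell\ge1$, and write $L=L_\ell$ and $N=N_{\min J_\ell}$. By \eqref{eq:J},
$N^{-1/8}\le N^{-\delta}\le L^{-2}$.

Take two special sequences $(\bb_k)$ and $(\bb'_k)$, and vectors
$v_k\in V(\bb_k)$ and $v'_k\in V(\bb'_k)$. If $\bb_k$ and $\bb'_{k'}$ have
different types, then $|\beta(v_k,v'_{k'})|\le L^{-2}$ by \eqref{eq:orth}. If
they have the same type, then
\[
 (\bb_1,\ldots,\bb_{k-1})=(\bb'_1,\ldots,\bb'_{k'-1}),
\]
and in particular $k=k'$. In that case either $\bb_k=\bb'_k$, and
$\beta(v_k,v'_k)=0$ by \eqref{eq:isotropic}, or $k$ is the first index at which
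the two special sequences differ. The latter happens for at most one $k$, and
then $|\beta(v_k,v'_k)|\le\rho_{\ell-1}^2$. It follows that
\[
 \kappa(G_\ell,G_\ell)\le(\rho_{\ell-1}^2+1)L^{2\delta-1},\qquad
 \gamma(G_\ell,G_\ell)\le2\rho_{\ell-1}^2L^{-2\delta}\le2^{-\ell},
\]
where the last inequality is \eqref{eq:L}.

If $0\le m<\ell$, then $G_m\subset D_{\ell-1}$. By \eqref{eq:A} and
\eqref{eq:J},
\[
 \kappa(G_\ell,G_m)\le LN^{-1/4},\qquad
 \gamma(G_\ell,G_m)\le\rho_\ell^3N^{-\delta}\le2^{-\ell}.
\]
Hence $\sum_{\ell,m\ge0}\gamma(G_\ell,G_m)<\infty$.

Now let $\ell\ge0$. A vector of $\Lambda_n$ has the form
$M_n^{\delta-1/2}(s_1+s_2)$, where each $s_i$ is a sum of $M_n$ disjointly
supported elements of $D_0$. By \eqref{eq:unit}, we may apply
\eqref{eq:linkgamma} to $G_\ell$ with $A=2\rho_\ell N_{2n-1}^{\,\ell}$. This
gives $\gamma(\Lambda_n,G_\ell)\le c_{\ell,n}$. If $\ell\ge1$ and $n<n_\ell$,
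the supports are disjoint and $\gamma(\Lambda_n,G_\ell)=0$. Consequently
\[
 \sum_{\ell\ge0}\sum_{n\ge1}\gamma(\Lambda_n,G_\ell)
 \le\sum_nc_{0,n}+\sum_{\ell\ge1}2^{-\ell}<\infty .
\]
The remaining terms were estimated in Lemma~\ref{lem:links}.
\end{proof}

\section{The uniformly convex space}

For $G\in\cG$ and $u\in\spn G$, let $\norm u_G$ be the infimum of
$\sum_i|\lambda_i|$ over all finite representations $u=\sum_i\lambda_ig_i$ with
$g_i\in G$. Then
\[
 \norm u_2\le h_G\norm u_G,\qquad
 |\beta(u,u')|\le\kappa(G,G')\norm u_G\norm{u'}_{G'}.
\]
Let $Z$ be the space of finitely supported families $z=(z_{G,k})$, indexed by
$G\in\cG$ and integers $k\ge0$, with $z_{G,k}\in\spn G$. Define
\begin{gather*}
 a(z)=\Bigl(\sum_{G,k}\bigl(2^{-\theta k}\norm{z_{G,k}}_G\bigr)^p\Bigr)^{1/p},
 \qquad
 b(z)=\Bigl(\sum_{G,k}
   \bigl(2^{(1-\theta)k}h_G^{-1}\norm{z_{G,k}}_2\bigr)^p\Bigr)^{1/p},\\
 \norm z_Z=\bigl(a(z)^p+b(z)^p\bigr)^{1/p},\qquad Sz=\sum_{G,k}z_{G,k}.
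\end{gather*}
Since $G_0$ spans $c_{00}$, the map $S\colon Z\to c_{00}$ is onto. Put
\[
 \norm x=\inf\{\norm z_Z:Sz=x\}\qquad(x\in c_{00}).
\]

\begin{lemma}\label{lem:beta}
The form $\beta$ is bounded with respect to $\norm\cdot$, and $\norm\cdot$ is a
norm on $c_{00}$.
\end{lemma}

\begin{proof}
Let $\norm z_Z,\norm{z'}_Z\le1$. The number $|\beta(z_{G,k},z'_{G',k'})|$ is at
most
\[
 2^{\theta(k+k')}\kappa(G,G'),\qquad\text{and also at most}\qquad
 2^{-(1-\theta)(k+k')}h_Gh_{G'} .
\]
The geometric mean of these bounds with weights $4\delta$ and $1-4\delta$ equals
$2^{-4\delta(k+k')}\gamma(G,G')$. By Proposition~\ref{prop:summable}, this is
summable over $G,G',k,k'$. So $\beta$ is bounded. Since $\beta$ is nondegenerate
on $c_{00}$, the seminorm $\norm\cdot$ is a norm.
\end{proof}

Let $X$ be the completion of $(c_{00},\norm\cdot)$. It is separable, and $\beta$
extends to a bounded form on $X\times X$, which we still denote by $\beta$.

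\begin{lemma}\label{lem:interp}
If $a(z)\le\alpha$ and $b(z)\le\alpha$, then
\begin{equation}\label{eq:interp}
 \norm{Sz}\le3\alpha^{1-\theta}b(z)^\theta .
\end{equation}
For $G\in\cG$ one has $\norm x\le2$ on $G$, and
\begin{equation}\label{eq:small}
 \norm u\le6\norm u_2^\theta\qquad(u\in\spn G,\ \norm u_G\le2).
\end{equation}
A sequence in $G$ which converges weakly in $\cH$ converges weakly in $X$ to the
same limit.
\end{lemma}

\begin{proof}
We may assume that $z\ne0$. Choose an integer $s\ge0$ with
$2^s\le\alpha/b(z)<2^{s+1}$. Define $z'$ by $z'_{G,k+s}=z_{G,k}$, with all other
entries zero. Then $Sz'=Sz$ and
\[
 a(z')=2^{-\theta s}a(z)\le2\alpha^{1-\theta}b(z)^\theta,\qquad
 b(z')=2^{(1-\theta)s}b(z)\le\alpha^{1-\theta}b(z)^\theta .
\]
This proves \eqref{eq:interp}. The next two assertions follow by considering
families supported at the single index $(G,0)$.

Let $x_t\in G$ converge weakly in $\cH$ to $x$. Then $x\in G$, so every convex
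combination $u$ of the vectors $x_t-x$ satisfies $\norm u_G\le2$. By Mazur's
theorem and \eqref{eq:small}, every subsequence of $(x_t-x)$ has convex
combinations of arbitrarily small norm in $X$. Hence $x_t-x\to0$ weakly in $X$.
\end{proof}

In particular, $(e_n)$ and $(f_n)$ are weakly null in $X$. Since
$\beta(e_n,f_n)=1$, the form $\beta$ is not compact.

\begin{proposition}\label{prop:convex}
The modulus of convexity of $X$ has power type $q$; in particular, $X$ is
reflexive. Moreover, there is a constant $C$ such that
\begin{equation}\label{eq:type}
 \av\Bigl\|\sum_{t=1}^N\sigma_tx_t\Bigr\|\le CN^{1-\theta/2}
 \qquad(N\ge1,\ x_1,\ldots,x_N\in B_X).
\end{equation}
\end{proposition}

\begin{proof}
By density it suffices to consider vectors of $c_{00}$ of norm less than one.
Such vectors have lifts to $Z$ of norm less than one. The space $(Z,b)$ is
isometric to a subspace of $\ell_p(\cH)$, and $p>2$. Hence it has type $2$ and
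satisfies Clarkson's inequality
\[
 b\Bigl(\frac{z+z'}2\Bigr)^p+b\Bigl(\frac{z-z'}2\Bigr)^p
 \le\frac{b(z)^p+b(z')^p}2 .
\]

Let $z,z'$ be such lifts of $x,y$, and put $d=(z-z')/2$. The convexity of $a^p$
and Clarkson's inequality give $\norm{(x+y)/2}^p\le1-b(d)^p$. By
\eqref{eq:interp}, $\norm{x-y}\le6b(d)^\theta$. Since $p/\theta\le q$, we obtain
\[
 \Bigl\|\frac{x+y}2\Bigr\|^p\le1-\Bigl(\frac{\norm{x-y}}6\Bigr)^q .
\]
This proves the first assertion.

If $z_t$ lifts $x_t$, then \eqref{eq:interp} with $\alpha=N$ and Jensen's
inequality yield
\[
 \av\Bigl\|\sum_t\sigma_tx_t\Bigr\|
 \le3N^{1-\theta}\Bigl(\av\,b\Bigl(\sum_t\sigma_tz_t\Bigr)\Bigr)^\theta
 \le CN^{1-\theta}N^{\theta/2}.\qedhere
\]
\end{proof}

Enumerate the indices $(G,k)$ by the positive integers $\nu$. Let $P_m$ be the
set of all $Sz$ such that $\norm z_Z\le1$ and $z$ is supported in $[1,m]$. Then
$P_m\subset B_X$. Moreover, $P_m$ is contained in a multiple of the absolutely
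convex hull of finitely many members of $\cG$.

\begin{lemma}\label{lem:split}
Every sequence in $c_{00}$ with $\norm{x_t}<1$ has a subsequence which can be
written as $x_t=x'_t+x''_t$, with $x'_t,x''_t\in B_X$, so that
\begin{enumerate}
\item $\sup_t\operatorname{dist}(x'_t,P_m)\to0$ as $m\to\infty$;
\item $\norm{\sum_{t\in F}\sigma_tx''_t}\le|F|^{1/p}$ for all finite sets $F$
and all signs.
\end{enumerate}
In this situation $(x''_t)$ is weakly null. For every bounded sequence $(y_t)$
in $X$ and every bounded form $B$, one has $B(x''_t,y_t)\to0$ and
$B(y_t,x''_t)\to0$.
\end{lemma}

\begin{proof}
Choose lifts $z_t$ with $\norm{z_t}_Z<1$. Let $c_t(\nu)$ be the $Z$-norm of the
restriction of $z_t$ to the index $\nu$. Then $\norm{c_t}_p=\norm{z_t}_Z$.
Passing to a subsequence, we may assume that $c_t$ converges pointwise to some
$c\in\ell_p$. Passing to a further subsequence, we find $m_1<m_2<\cdots$ such
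that $z_t$ is supported in $[1,m_{t+1}]$ and
\[
 \norm{(c_t-c)\mathbf 1_{[1,m_t]}}_p<1/t .
\]
Let $x'_t$ and $x''_t$ be the images under $S$ of the restrictions of $z_t$ to
$[1,m_t]$ and to $(m_t,m_{t+1}]$.

The latter intervals are disjoint, which gives (2). If $m_t\le m$, then
$x'_t\in P_m$. Otherwise
$\operatorname{dist}(x'_t,P_m)\le\norm{c\mathbf 1_{(m,\infty)}}_p+1/t$. This
gives (1).

By (2), the averages of every subsequence of $(x''_t)$ tend to zero, so
$(x''_t)$ is weakly null. By \eqref{eq:signs}, (2) and \eqref{eq:type}, there is
a constant $C'$ such that, for all signs $\eps_t$ and all finite sets $F$,
\[
 \Bigl|\sum_{t\in F}\eps_tB(x''_t,y_t)\Bigr|\le C'|F|^{1/p+1-\theta/2}.
\]
The exponent equals $1-\theta(1-\theta)/2<1$. Hence $B(x''_t,y_t)\to0$. The same
argument applies to the transposed form.
\end{proof}

\section{The bilinear forms}

Throughout this section $B$ is a bounded bilinear form on $X\times X$.

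\begin{proposition}\label{prop:zero}
Let $((x_t,y_t))_{t\ge1}$ be a disjoint family in some $D_m$, and suppose that
$\beta(x_t,y_t)=0$ for all $t$. Then $B(x_t,y_t)\to0$.
\end{proposition}

\begin{proof}
Otherwise, after passing to a subsequence and changing the sign of $B$ if
necessary, there is $\eps>0$ with $B(x_t,y_t)\ge\eps$ for all $t$. Fix
$\ell>m$, and write $L=L_\ell$.

Apply Proposition~\ref{prop:thin} in $D_{\ell-1}$, first to $(x_t)$ and then to
the corresponding subsequence of $(y_t)$. We obtain an infinite set $M$ and a
constant $C$ which serve for both sequences. After discarding finitely many
elements of $M$, all pairs with $t\in M$ are supported in
$\bigcup_{n>n_\ell}I_n$.

By \eqref{eq:scales}, $CN_{j-1}^{\,\ell-1}\le N_j^{1/4}$ for all sufficiently
large $j\in J_\ell$. For such $j$, and any $F\subset M$ with $|F|=N_j$, the
vector $z=N_j^{-1/2}\sum_{t\in F}x_t$ satisfies $[z,D_{\ell-1}]\le N_j^{-1/4}$.
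It also satisfies $\norm z_2\le\rho_{\ell-1}$, because the supports are
disjoint. Thus $z\in A_\ell^j$, and the same holds with $y_t$ in place of $x_t$.
So $((x_t,y_t))_{t\in F}$ is a block of type $j$.

Each set $J_\ell(\mathbf s)$ is infinite. We can therefore choose successively
disjoint sets $F_1,\ldots,F_L\subset M$ whose blocks form a special sequence.
For all signs, the vectors
\[
 v=L^{\delta-1/2}\sum_{k=1}^L|F_k|^{-1/2}\sum_{t\in F_k}\sigma_tx_t,\qquad
 w=L^{\delta-1/2}\sum_{k=1}^L|F_k|^{-1/2}\sum_{t\in F_k}\sigma_ty_t
\]
belong to $G_\ell$, and hence have norm at most $2$. By \eqref{eq:signs},
\[
 4\norm B\ge\av B(v,w)
 =L^{2\delta-1}\sum_{k=1}^L\frac1{|F_k|}\sum_{t\in F_k}B(x_t,y_t)
 \ge\eps L^{2\delta}.
\]
By \eqref{eq:L}, $L_\ell^{2\delta}\ge2^\ell$. This is a contradiction for large
$\ell$.
\end{proof}

\begin{lemma}\label{lem:lambda}
The limit
\[
 \lambda(B)=\lim_nB(e_n,f_n)
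\]
exists. If $\lambda(B)=0$, then $B(x_t,y_t)\to0$ for every infinite disjoint
family $((x_t,y_t))$ in any $D_m$.
\end{lemma}

\begin{proof}
Let $((x_t,y_t))$ be a disjoint family in $D_m$. Suppose that $n_1<n_2<\cdots$
lie outside all its supports. The numbers $\mu_t=\beta(x_t,y_t)$ are rational,
and $|\mu_t|\le\rho_m^2$. By Lemma~\ref{lem:D}, the two families
\[
 (x_t+\mu_te_{n_t},\,y_t-f_{n_t}),\qquad(x_t-\mu_te_{n_t},\,y_t+f_{n_t})
\]
are disjoint families in some $D_{m'}$. The form $\beta$ vanishes on each of
these pairs. The sum of the values of $B$ on the two pairs with index $t$ is
$2B(x_t,y_t)-2\mu_tB(e_{n_t},f_{n_t})$. Proposition~\ref{prop:zero} therefore
gives
\begin{equation}\label{eq:compare}
 B(x_t,y_t)-\mu_tB(e_{n_t},f_{n_t})\longrightarrow0 .
\end{equation}

Apply this with $(x_t,y_t)=(e_{n'_t},f_{n'_t})$, where
$n'_1<n_1<n'_2<n_2<\cdots$. It shows that the bounded sequence $(B(e_n,f_n))$
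cannot have two different cluster points. So $\lambda(B)$ exists.

Every subsequence of a disjoint family has a further subsequence whose supports
omit infinitely many integers. Hence the second assertion also follows from
\eqref{eq:compare}.
\end{proof}

\begin{lemma}\label{lem:continuous}
Suppose that $\lambda(B)=0$, and let $G,G'\in\cG$. Then $B$ is jointly
continuous on $G\times G'$ for the weak topology of $\cH$.
\end{lemma}

\begin{proof}
This topology is metrizable on $G$ and $G'$. Let $x_t\to x$ in $G$ and
$y_t\to y$ in $G'$. It suffices to show that $B(x_t,y_t)\to B(x,y)$ along a
subsequence. Choose $m$ with $G\cup G'\subset D_m$.

The limits $x$ and $y$ are finitely supported, and the convergence holds in
every coordinate. After passing to a subsequence, we can thus find
$r_0<r_1<\cdots$ such that
\begin{enumerate}
\item $x$ and $y$ are supported in $[1,r_0]$;
\item $x_t$ and $y_t$ are supported in $[1,r_t]$;
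\item the restrictions of $x_t-x$ and $y_t-y$ to $[1,r_{t-1}]$ have norm less
than $1/t$ in $X$.
\end{enumerate}
Restrict $x_t$ and $y_t$ to $(r_{t-1},r_t]$, and replace each coordinate by a
sufficiently close rational one of no larger norm. Since $D_m$ is solid, this
produces a disjoint family $((\tilde x_t,\tilde y_t))$ in $D_m$ with
\[
 \norm{x_t-x-\tilde x_t}<1/t,\qquad\norm{y_t-y-\tilde y_t}<1/t .
\]
By Lemma~\ref{lem:lambda}, $B(\tilde x_t,\tilde y_t)\to0$. The sequences are
bounded in $X$, so $B(x_t-x,y_t-y)\to0$. By Lemma~\ref{lem:interp}, both
$B(x_t-x,y)$ and $B(x,y_t-y)$ tend to zero as well. Hence
$B(x_t,y_t)\to B(x,y)$.
\end{proof}

\begin{proposition}\label{prop:compact}
The form $B$ is compact if and only if $\lambda(B)=0$.
\end{proposition}

\begin{proof}
If $B$ is compact, then $\lambda(B)=0$, because $(e_n)$ and $(f_n)$ are weakly
null. Conversely, suppose that $\lambda(B)=0$.

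Let $U$ be a finite union of members of $\cG$. By Lemma~\ref{lem:continuous} and
compactness, the functions $B(x,\cdot)$, $x\in U$, form a totally bounded subset
of $\ell_\infty(U)$. This property is preserved when $U$ is replaced, in both
places, by a multiple of its absolutely convex hull. Hence
\begin{equation}\label{eq:tb}
 \{B(x,\cdot):x\in P_m\}\ \text{ is totally bounded in }\ell_\infty(P_m)
 \quad\text{for every }m .
\end{equation}

Assume that $B$ is not compact. Then there are weakly null sequences $(x_t)$ and
$(y_t)$ with $\inf_t|B(x_t,y_t)|>0$. We may take them in $c_{00}$ and of norm
less than one. Pass to a subsequence along which both are split as in
Lemma~\ref{lem:split}. By that lemma, $(y'_t)$ is weakly null, and
\[
 B(x_t,y_t)-B(x'_t,y'_t)=B(x''_t,y_t)+B(x'_t,y''_t)\longrightarrow0 .
\]
So we may assume that $|B(x'_t,y'_t)|\ge\eta>0$ for all $t$.

Let $\eps>0$. Choose $m$ and $\tilde x_t,\tilde y_t\in P_m$ with
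$\norm{x'_t-\tilde x_t}\le\eps$ and $\norm{y'_t-\tilde y_t}\le\eps$ for all $t$.
By \eqref{eq:tb}, there is an infinite set $M$ such that
$|B(\tilde x_t-\tilde x_s,y)|\le\eps$ for all $s,t\in M$ and $y\in P_m$. For
$s,t\in M$ it follows that
\[
 |B(x'_t,y'_t)-B(x'_s,y'_t)|\le\eps+4\eps\norm B .
\]
Fix $s$ and let $t\to\infty$ in $M$. Since $B(x'_s,y'_t)\to0$, we obtain
$\eta\le\eps(1+4\norm B)$. This is a contradiction for small $\eps$.
\end{proof}

\section{The projective tensor square}

So far we know that $\lambda$ is a functional on $(X\tp X)^*$ whose kernel
consists of the compact forms. We now use the sets $\Lambda_n$ to show that
$\lambda$ is given by an element of $X\tp X$. Put
\[
 u_n=\frac1{|I_n|}\sum_{i\in I_n}e_i\otimes f_i .
\]

\begin{proposition}\label{prop:tau}
The sequence $(u_n)$ converges in norm to some $\tau\in X\tp X$, and
$\langle B,\tau\rangle=\lambda(B)$ for every bounded form $B$.
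\end{proposition}

\begin{proof}
Fix $n$, and write $\varphi=\varphi_n$. The vectors \eqref{eq:links} have norm at
most $2$ in $X$. So \eqref{eq:signs} gives, for each $E\in\mathcal E_n$,
\[
 \Bigl\|\frac1{M_n}\sum_{i\in E}
 (e_{\varphi(i)}+e_i)\otimes(f_{\varphi(i)}-f_i)\Bigr\|_\pi\le4M_n^{-2\delta}.
\]
For $k\in I_n$, let $\bar e_k$ and $\bar f_k$ be the averages of the $e_i$ and of
the $f_i$ over $i\in\varphi^{-1}(k)$. Average the last estimate over
$E\in\mathcal E_n$. All fibres of $\varphi$ have the same size, so the result is
\[
 \Bigl\|u_n-u_{n+1}+\frac1{|I_n|}\sum_{k\in I_n}
 (\bar e_k\otimes f_k-e_k\otimes\bar f_k)\Bigr\|_\pi\le4M_n^{-2\delta}.
\]
The vectors $\bar e_k$ and $\bar f_k$ lie in the convex hull of $G_0$. By
Lemma~\ref{lem:design}(3), their norms in $\cH$ are at most $M_n^{-1/2}$. By
\eqref{eq:small}, their norms in $X$ are at most $6M_n^{-\theta/2}$. Hence
\[
 \norm{u_n-u_{n+1}}_\pi\le4M_n^{-2\delta}+24M_n^{-\theta/2},
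\]
which is summable in $n$. Let $\tau$ be the limit of $(u_n)$. Since
$\min I_n\to\infty$, we have
$\langle B,\tau\rangle=\lim_n\langle B,u_n\rangle=\lambda(B)$.
\end{proof}

\begin{corollary}\label{cor:reflexive}
The space $X\tp X$ is reflexive.
\end{corollary}

\begin{proof}
Let $x_t,y_t\in B_X$. Passing to a subsequence, we may assume that $x_t\to x$ and
$y_t\to y$ weakly, and that $\beta(x_t-x,y_t-y)\to\mu$. Let $B$ be a bounded form.
Since $\lambda(\beta)=1$, the form $B-\lambda(B)\beta$ is compact by
Proposition~\ref{prop:compact}. Thus $B(x_t-x,y_t-y)\to\mu\lambda(B)$, and
\[
 B(x_t,y_t)\longrightarrow B(x,y)+\mu\langle B,\tau\rangle .
\]
In other words, $x_t\otimes y_t$ converges weakly to $x\otimes y+\mu\tau$, which
is an element of $X\tp X$.

By the Eberlein--\v Smulian theorem, the set $\{x\otimes y:x,y\in B_X\}$ is
relatively weakly compact. By Krein's theorem, its closed convex hull is weakly
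compact. This hull is the unit ball of $X\tp X$.
\end{proof}

Let $T\colon X\to X^*$ be the operator of $\beta$. The dual space $\cL(X,X^*)$ is
reflexive by Corollary~\ref{cor:reflexive}. The other assertions of
Theorem~\ref{thm:main} are contained in Propositions~\ref{prop:convex},
\ref{prop:compact} and~\ref{prop:tau}. This completes the proof of that theorem.

\begin{remark}
The restriction $q>2$ is necessary. Let $E$ be infinite-dimensional with modulus
of convexity of power type $2$. Then $E^*$ has modulus of smoothness of power
type $2$, and it is well known that such a space contains a normalized basic
sequence $(\phi_n)$ with an upper $\ell_2$-estimate. The forms
$\sum_na_n\phi_n(x)\phi_n(y)$, with $(a_n)\in\ell_\infty$, make up a copy of
$\ell_\infty$ in $\cL(E,E^*)$.
\end{remark}

\section{Relation with norm attainment and polynomials}

Without the approximation property, condition (1) of Theorem~\ref{thm:holub}
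does not imply condition (3) either.

\begin{proposition}\label{prop:attain}
There is a Banach space $X_1$, isomorphic to $X$, such that $\cL(X_1,X_1^*)$ is
reflexive and contains an operator which does not attain its norm.
\end{proposition}

\begin{proof}
Choose $R>1+2\norm\beta$, and put
\[
 W=\Bigl\{R\sum_n\frac n{n+1}(s_ne_n+t_nf_n):
 \sum_n(|s_n|+|t_n|)\le1\Bigr\}\subset2RB_X .
\]
Since $(e_n)$ and $(f_n)$ are weakly null, $W$ is the image of the unit ball of
$\ell_1$ under a weak-star to weak continuous operator. Hence $W$ is weakly
compact, and the convex hull $U$ of $B_X\cup W$ is the closed unit ball of an
equivalent norm. Let $X_1$ be $X$ with this norm.

On $W\times W$ the supremum of $|\beta|$ equals $R^2$, and it is not attained. If
one argument lies in $B_X$ and the other in $B_X\cup W$, then
$|\beta|\le2R\norm\beta<R^2$. Therefore $T\colon X_1\to X_1^*$ has norm $R^2$,
whereas $|\beta(x,y)|<R^2$ for all $x,y\in U$. As $X_1$ is reflexive, every
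functional $Tx$ attains its norm on $U$. So $\norm{Tx}<R^2$ for all $x\in U$.
\end{proof}

For a reflexive space $E$ with the compact approximation property, the space
$\mathcal P(^2E)$ of continuous $2$-homogeneous polynomials is reflexive only if
all its members are weakly sequentially continuous \cite{Mujica}. The
approximation hypothesis is needed here too.

\begin{corollary}
For $E=X\oplus_2X$ the space $\mathcal P(^2E)$ is reflexive, and it contains a
polynomial which is not weakly sequentially continuous.
\end{corollary}

\begin{proof}
The space $\mathcal P(^2E)$ embeds isomorphically into $\cL(E,E^*)$, which is
isomorphic to a direct sum of four copies of $\cL(X,X^*)$. The polynomial
$(x,y)\mapsto\beta(x,y)$ takes the value one on the weakly null sequence
$((e_n,f_n))$.
\end{proof}

Two related questions are not answered by our construction. We do not know
whether (3) implies (2) in Theorem~\ref{thm:holub} without an approximation
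hypothesis. Nor do we know whether $\cL(E,E)$ can be reflexive for an
infinite-dimensional space $E$.

\begin{thebibliography}{99}

\bibitem{AH}
S.~A. Argyros and R.~G. Haydon,
\emph{A hereditarily indecomposable $\mathcal L_\infty$-space that solves the
scalar-plus-compact problem},
Acta Math. \textbf{206} (2011), 1--54.

\bibitem{AMRR}
A.~Avil\'es, G.~Mart\'inez-Cervantes, J.~Rodr\'iguez, and A.~Rueda Zoca,
\emph{Topological properties in tensor products of Banach spaces},
arXiv:2202.00371, 2022.

\bibitem{Beauzamy}
B.~Beauzamy,
\emph{Espaces d'interpolation r\'eels: topologie et g\'eom\'etrie},
Lecture Notes in Math. \textbf{666}, Springer, Berlin, 1978.

\bibitem{DJM}
S.~Dantas, M.~Jung, and G.~Mart\'inez-Cervantes,
\emph{On the existence of non-norm-attaining operators},
J. Inst. Math. Jussieu \textbf{22} (2023), 1023--1035.

\bibitem{Davie}
A.~M. Davie,
\emph{The approximation problem for Banach spaces},
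Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem{Enflo}
P.~Enflo,
\emph{A counterexample to the approximation problem in Banach spaces},
Acta Math. \textbf{130} (1973), 309--317.

\bibitem{GS}
G.~Godefroy and P.~D. Saphar,
\emph{Duality in spaces of operators and smooth norms on Banach spaces},
Illinois J. Math. \textbf{32} (1988), 672--695.

\bibitem{GM}
W.~T. Gowers and B.~Maurey,
\emph{The unconditional basic sequence problem},
J. Amer. Math. Soc. \textbf{6} (1993), 851--874.

\bibitem{Hamad}
S.~Hamad,
\emph{Tensor products and the isomorphic theory of Daugavet spaces},
arXiv:2611.02060, 2026.

\bibitem{Holub}
J.~R. Holub,
\emph{Reflexivity of $L(E,F)$},
Proc. Amer. Math. Soc. \textbf{39} (1973), 175--177.

\bibitem{Kalton}
N.~J. Kalton,
\emph{Spaces of compact operators},
Math. Ann. \textbf{208} (1974), 267--278.

\bibitem{MR}
B.~Maurey and H.~P. Rosenthal,
\emph{Normalized weakly null sequence with no unconditional subsequence},
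Studia Math. \textbf{61} (1977), 77--98.

\bibitem{Mujica}
J.~Mujica,
\emph{Reflexive spaces of homogeneous polynomials},
Bull. Polish Acad. Sci. Math. \textbf{49} (2001), 211--222.

\bibitem{NW}
N.~Nisan and A.~Wigderson,
\emph{Hardness vs randomness},
J. Comput. System Sci. \textbf{49} (1994), 149--167.

\bibitem{Ruckle}
W.~H. Ruckle,
\emph{Reflexivity of $L(E,F)$},
Proc. Amer. Math. Soc. \textbf{34} (1972), 171--174.

\bibitem{RZ}
A.~Rueda Zoca,
\emph{Superreflexive tensor product spaces},
arXiv:2409.20220, 2024.

\bibitem{Ryan}
R.~A. Ryan,
\emph{Introduction to Tensor Products of Banach Spaces},
Springer, London, 2002.

\end{thebibliography}
\end{document}
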